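# Persistent memory of a Brownian tracer at finite obstacle density

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a Brownian particle among overlapping hard spheres, the long-time tail of the velocity autocorrelation function $Z(t)$ is known to first order in the obstacle density. We determine it at fixed density, without any expansion. In the plane we prove $Z(t)\simeq-At^{-2}$ at every density below the percolation threshold. In three dimensions $Z(t)\simeq-At^{-5/2}$ as long as the obstacles do not percolate. The amplitude is expressed through the polarizability of one additional obstacle and reduces to the known value in the dilute limit. For $d\ge4$ the familiar law $t^{-(d+2)/2}$ fails at every positive density, because narrow necks produce the slower decay $t^{-2-2/(2d-3)}$. This exponent also governs the localized phase, where it gives $t^{-4}$ in the plane instead of the previously proposed $t^{-3}$.

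## 1. Introduction

In the classical picture of Brownian motion, successive displacements become independent after a short time. Alder and Wainwright [1] found that momentum conservation spoils this picture in fluids, where the velocity autocorrelation function (VACF) decays algebraically. A frozen environment also creates memory. For the ballistic Lorentz model, kinetic theory predicts a negative tail $t^{-(d+2)/2}$ in $d$ dimensions [2].

Franosch, Höfling, Bauer and Frey [3] obtained the same tail for a Brownian tracer. They solved the problem of a single obstacle, which gives the VACF to first order in the density $n$, and argued that the tail survives at finite density. Their calculation takes $n\to0$ before $t\to\infty$. At fixed $n$, however, the tracer eventually meets arbitrarily many obstacles, including clusters that enclose almost sealed cavities.

Here we take $t\to\infty$ at fixed density. Instead of placing one obstacle in empty space, we add one obstacle to the full random array. The response to this insertion determines the hydrodynamic tail exactly. A separate geometric estimate controls the cavities and shows when they take over.

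Section 2 recalls earlier work, and Sec. 3 defines the model and states the results. The geometry of the void space is treated in Sec. 4 and the additional obstacle in Sec. 5. Section 6 passes to an effective medium, and Sec. 7 derives the tails. The amplitude is discussed in Sec. 8, and Sec. 9 concludes.

## 2. Dilute theory, mode coupling and narrow necks

We set the obstacle radius and the bare diffusion coefficient to one. The first-order formulas of Ref. [3] then have the tails
$$Z(t)\simeq-\frac{\pi n}{2t^2}\quad(d=2),\qquad Z(t)\simeq-\frac{\sqrt\pi\,n}{4t^{5/2}}\quad(d=3).\tag{1}$$

At finite density, phenomenological mode-coupling theory [4] relates the tail to fluctuations of a coarse-grained diffusion tensor, which were approximated by projecting on the scatterer density. Machta and Moore [5] argued that narrow gaps give a competing tail for ballistic tracers, dominant for $d>3$ and in the localized phase. In the plane their tail is $t^{-3}$, and this exponent was later proposed for Brownian tracers as well [6]. The diffusive conductance of a gap was estimated by Halperin, Feng and Sen [7].

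Rigorous upper bounds of order $t^{-(d+2)/2}$ are known for uniformly elliptic media [8], as is the covariance structure of the corrector [9]. Quantitative homogenization has been extended to lattice percolation clusters [10] and to suitably separated holes [11]. These results do not cover overlapping obstacles, whose gaps can be arbitrarily narrow.

We borrow two methods from this literature: the combination of sensitivity estimates with hole filling [8,12], and the two-scale expansion of a dual problem [9]. The treatment of necks builds on Kerstein's Voronoi network [13].

## 3. Brownian tracer in the void space

The obstacle centers form a Poisson process $\Pi$ of density $n$ in $\mathbb R^d$, $d\ge2$. Let $\delta(x)=\operatorname{dist}(x,\Pi)-1$ be the clearance, $V=\{\delta>0\}$ the void space, and $V_\infty$ its unbounded part. Their volume fractions are $\varphi$ and $\theta$.

The tracer $X_t$ is generated by the Neumann Laplacian, defined by the form $\int_V|\nabla h|^2$ on $H^1(V)$. As in Ref. [3], the mean-square displacement $\delta r^2(t)$ is averaged over the disorder and over all starting points in $V$, and $Z=(2d)^{-1}\partial_t^2\,\delta r^2$. For a stationary field $h$ we write $\langle h\rangle=\mathbb E[1_V(0)h(0)]$.

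For a Laplace variable $\mu=R^{-2}$, put
$$\mathcal E(h,k)=\int_V(\mu hk+\nabla h\cdot\nabla k).$$
Suppose that $\mathcal E(h,k)=\int_V(fk+g\cdot\nabla k)$ for all compactly supported $k\in H^1(V)$. Testing with $e^{2\xi}h$, where $|\nabla\xi|\le1/(2R)$, gives
$$\int_Ve^{2\xi}(\mu h^2+|\nabla h|^2)\le C\int_Ve^{2\xi}(R^2f^2+|g|^2).\tag{2}$$
The Lax–Milgram lemma in these weighted spaces gives existence and uniqueness in every configuration.

For a unit vector $e$, the *corrector* $\chi=\chi_\mu$ and the function $u=e\cdot x+\chi$ solve
$$\int_V(\mu\chi k+\nabla u\cdot\nabla k)=0.\tag{3}$$
A superscript $i$ will indicate that $e$ is the $i$th basis vector.

Regard $\nabla$ as a closed operator on stationary fields, and let $\nu$ be the spectral measure of $\nabla\nabla^*$ in the constant field $e$. Then $\nabla u=\mu(\mu+\nabla\nabla^*)^{-1}e$ and $\mu\chi=-\nabla^*\nabla u$. For $1<\tau\le2$ and $\psi=\chi_\mu-\chi_{\tau\mu}$, it follows that
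$$\langle\chi^2\rangle=\int\frac{\lambda\,d\nu}{(\lambda+\mu)^2},\qquad\langle\psi^2\rangle=\int\frac{(\tau-1)^2\mu^2\lambda\,d\nu}{(\lambda+\mu)^2(\lambda+\tau\mu)^2}.\tag{4}$$
The formula for $\langle|\nabla\psi|^2\rangle$ has one more factor $\lambda$.

To connect $\nu$ with the VACF, let $m_2(x)=\mu\int_0^\infty e^{-\mu t}E_x[(e\cdot(X_t-x))^2]\,dt$. The resolvent equations for $e\cdot x$ and $(e\cdot x)^2$ give
$$\mathcal E(m_2,k)=2\int_V(k\,e\cdot\nabla u-\chi\,e\cdot\nabla k).$$
Letting $k\to1$ yields $\mu\langle m_2\rangle=2\int\mu(\mu+\lambda)^{-1}d\nu$. Hence
$$Z(t)=-\frac1\varphi\int\lambda e^{-\lambda t}\,d\nu,\tag{5}$$
so $|Z|$ is completely monotone, as noted in Ref. [6]. The conductivity is $\kappa=\nu(\{0\})$. The long-time diffusion coefficient is $D=\kappa/\varphi$, and its value on $V_\infty$ is $D_\infty=\kappa/\theta$.

Let $n_c$ be the percolation threshold of the obstacles. For $n<n_c$ the diameters of obstacle clusters have exponential tails [14,15]. In the plane, $n_c\approx0.359$ is also the threshold of the void space [14,16]. With
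$$b=\frac2{2d-3},$$
we prove the following.

**(A)** For $d=2,3$ and $0<n<n_c$,
$$Z(t)\simeq-\frac{A}{t^{(d+2)/2}},\qquad A=\frac{2\pi Q}{\varphi\,\theta\,(4\pi D_\infty)^{(d+2)/2}},\tag{6}$$
where $\simeq$ means that the ratio tends to one as $t\to\infty$, and
$$Q=\frac nd\int_0^1\mathbb E\operatorname{tr}\big(\mathbb E[M\mid\Pi_\vartheta]^2\big)\,d\vartheta.\tag{7}$$
Here $M$ is the polarizability of an added obstacle, defined in Eqs. (26) and (27). The process $\Pi_\vartheta$ retains each center independently with probability $\vartheta$. Moreover $0<n\kappa'(n)^2<Q<\infty$, and as $n\to0$ the ratio of $A$ to the amplitude in Eq. (1) tends to one.

**(B)** For $d\ge4$ and $0<n<n_c$,
$$Z(t)=-t^{-2-b+o(1)}.\tag{8}$$
For $d\ge4$ there is no positive density at which $Z(t)=O(t^{-(d+2)/2})$.

**(C)** Equation (8) also holds, for any $d\ge2$, whenever the diameters of the void components have exponential tails. This is the case in the localized phase [15,16], in particular for $d=2$ and all $n>n_c$.

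## 4. Geometry of the void space

We let $R\to\infty$ and put $\ell=\lceil\ln^2R\rceil$. We write $X\prec Y$, or $X=O_\prec(Y)$, if
$$\mathbb P(|X|>R^\epsilon Y)\le C_{\epsilon,K}R^{-K}\quad\text{for all }\epsilon,K>0.$$
Such bounds hold simultaneously in polynomially many unit cells. All our variables have moments bounded by powers of $R$, so $\prec$ passes to $L^q$ norms up to errors $O(R^{-K})$. Conversely, bounds on all moments imply $\prec$. Until further notice $n<n_c$.

*Islands.* Enlarge the obstacles to radius $1+2\varepsilon_0$, with $\varepsilon_0\le1/10$ so small that they still do not percolate. Fill the holes of each enlarged cluster, and call the maximal filled clusters *islands*. They are disjoint compact sets with connected complements. Let $U$ be the complement of their union, and set
$$G=\{x:\operatorname{dist}(x,U)\le\varepsilon_0\},\qquad p=\mathbb P(0\in G)>0.$$
The clearance on $G$ is at least $\varepsilon_0$.

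Let $\rho(z)$ be the least integer $\rho\ge10d$ such that all islands meeting $B_{10\rho}(z)$ have diameter at most $\rho/10$. It has an exponential tail. The *good event* is that all islands meeting $B_{R^3}$ have diameter at most $\ell/10$. Its complement has probability $O(R^{-K})$ for every $K$.

Any two points of $U\cap B_{3\rho}(z)$ are joined within $U\cap B_{4\rho}(z)$. Indeed, they are not separated by the exterior of $B_{4\rho}(z)$ together with the islands touching it, nor by any one remaining island. By the Phragmén–Brouwer property of $\mathbb R^d$, the finite disjoint union of these closed sets does not separate them either. In particular $U$ is connected and $G\subset V_\infty$.

Chaining balls of radius comparable to $\varepsilon_0$ along such paths gives
$$\int_{G\cap B_{2\rho}(z)}|h-h_z|^2\le C\rho^C\int_{V_\infty\cap B_{5\rho}(z)}|\nabla h|^2,\tag{9}$$
where $h_z$ is the mean of $h$ over $G\cap B_\rho(z)$. For neighboring $z,z'\in\mathbb Z^d$, the quantity $|h_z-h_{z'}|^2$ is bounded by the right-hand side at $z$ or at $z'$.

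The Poincaré inequality on $\mathbb Z^d$ then gives, for $\ell\le s\le R^2$,
$$\int_{G\cap B_s}|h-\bar h|^2\prec s^2\int_{V_\infty\cap B_{Cs}}|\nabla h|^2,\tag{10}$$
with $\bar h$ the mean over $G\cap B_s$. Also $|G\cap B_s|\ge cs^d/\ell^d$. Comparing means at dyadic scales from $r$ to $R$, where the term $\mu h^2$ takes over, yields
$$r^{-d}\int_{G\cap B_r}h^2\prec r^{2-d}\,\mathcal E(h,h),\qquad\ell\le r\le R.\tag{11}$$
On the good event, Eqs. (10) and (11) hold for all $h$ with a factor $C\ell^C$.

We need one inequality without such a factor. For $R^\epsilon\le r\le R$, outside an event of probability $O(R^{-K})$, there is a number $\bar h$ with
$$\int_{G\cap(B_{5r}\setminus B_{2r})}\rho^2|h-\bar h|^2\le Cr^2\int_{V\cap(B_{6r}\setminus B_r)}|\nabla h|^2.\tag{12}$$
Here $\rho$ is evaluated at the nearest lattice point.

To prove this, set $\mathsf e_z=\rho(z)^{-d-1}\int_{V\cap B_{5\rho}(z)}|\nabla h|^2$. Since $\rho(z)\ge|x-z|/5$ for $x$ in this ball, $\sum_z\mathsf e_z\le C\int|\nabla h|^2$. Apply Hölder's inequality and the Sobolev–Poincaré inequality on the lattice annulus, with exponents $2d/(d-1)$ and $2d/(d+1)$. This gives
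$$\sum_z\rho^2|h_z-\bar h|^2\le C\Big(\sum_z\rho^C\Big)^{2/d}\sum_z\mathsf e_z.$$
On the good event, $\rho(z)$ equals its value computed from the centers in $B_{20\ell}(z)$ and capped at $\ell$. These truncated variables have bounded moments and range of dependence $40\ell$. Hoeffding's inequality on independent sublattices therefore gives $\sum_z\rho^C\le Cr^d$. Finally, by Eq. (9), the deviations $h-h_z$ contribute at most $C\ell^C\int|\nabla h|^2$. This proves Eq. (12).

A Lipschitz cutoff $\zeta$ can be *flattened*. On each island $I$ choose a point $x_I$, and replace $\zeta$ by
$$\zeta+\min\{1,\operatorname{dist}(x,U)/\varepsilon_0\}\,(\zeta(x_I)-\zeta).$$
The new gradient is supported in $G$ and is at most $C\rho$ times the old Lipschitz constant.

*Necks.* For statements about necks, we add two conditions to the good event. In $B_{R^3}$, Voronoi cells have diameter at most $\ell$, and balls of radius $\ell$ contain at most $\ell^{d+1}$ centers.

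Let $R^{-C}\le\eta\le\varepsilon_0$. Call a set of $d$ or $d+1$ centers *critical* if the smallest sphere through them has radius in $[1,1+\eta]$. By scaling, the $j$-tuples with one point fixed and radius below $\varrho$ have measure $c\varrho^{d(j-1)}$. Critical sets therefore have density $O(\eta)$. Let $N_\eta$ consist of the void points that have $\delta<\eta$ or lie within $10\ell$ of a critical set. Then $\mathbb P(0\in N_\eta)\prec\eta$.

Suppose that $x\in V\setminus N_\eta$ is joined within $V\cap B_\ell(x)$ to a point $x'$ with $\delta(x')\ge\eta$. We claim that they are joined by a polygon with clearance at least $\eta$ and at most $\ell^C$ segments, each lying in one Voronoi cell.

Let $y$ be a point of the original path, in a cell with center $x_i$. Consider the half-space
$$T_y=\{y':(y'-y)\cdot(y-x_i)\ge0\}.$$
On its intersection with the cell, the clearance is at least $\delta(y)$. This intersection contains a vertex. All its vertices are connected by edges in $T_y$, because monotone edge paths lead to the face that maximizes a linear function. Thus $y$ selects one component of the graph formed by those edges of the visited cells that lie in $V$.

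On a common face of two cells, the two half-spaces coincide and contain a vertex of the face, so the selection is unambiguous. It is also locally constant, since a maximizing vertex for a point close to $y$ is maximizing for $y$. Hence $x$ and $x'$ select the same component, and each reaches it by one segment.

Along an edge, the clearance is least either at a vertex or at the center of the smallest sphere through the $d$ adjacent centers. No critical set is nearby, so the edges used have clearance above $\eta$. This proves the claim.

Put $\delta_*=\min(\delta,\varepsilon_0)$, and let $h^\flat(x)$ be the mean of $h$ over $B_{\delta_*(x)/2}(x)$. Along a segment with arc length $s$,
$$\Big|\frac{dh^\flat}{ds}\Big|\le C\delta_*^{(1-d)/2}\Big(\delta_*^{-1}\int_{B_{\delta_*/2}}|\nabla h|^2\Big)^{1/2}.$$
A given point lies in these balls for an arc length of at most $C\delta_*$. The square of the last factor thus integrates to at most $C\int|\nabla h|^2$.

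Within a cell, $\delta_*\ge c\min\{\varepsilon_0,\eta+(s-s_0)^2\}$, where $s_0$ marks the least clearance on the segment. Therefore $\int\delta_*^{1-d}ds\le C(\ell+\eta^{3/2-d})$. Since $d-3/2=1/b$,
$$|h^\flat(x)-h^\flat(x')|^2\prec\eta^{-1/b}\int_{V\cap B_{C\ell}(x)}|\nabla h|^2.\tag{13}$$
Only the void component of $x$ enters the integral.

The usual Riesz-potential estimate bounds $h-h^\flat$ locally in $L^2$ by $C\|\nabla h\|_2$. Every point of $V_\infty$ lies in $U$ or is joined within its island to $\partial U$. Combining Eqs. (10) and (13), we obtain
$$\int_{(V_\infty\setminus N_\eta)\cap B_s}|h-\bar h|^2\prec(s^2+\eta^{-1/b})\int_{V_\infty\cap B_{Cs}}|\nabla h|^2.\tag{14}$$

Now let $P$ be a void component of diameter at most $\ell$, and let $\int_Ph=0$. Then $\int_Ph^2\le\int_P|h-h^\flat(x')|^2$ for any $x'\in P\setminus N_\eta$. Hence
$$\int_Ph^2\prec\eta^{-1/b}\int_P|\nabla h|^2+|P\cap N_\eta|\sup_Ph^2.\tag{15}$$
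This is trivial if $P\subset N_\eta$. Its proof does not use islands, so it also holds in the localized phase.

## 5. One additional scatterer

Let $\mathcal D_yF=F(\Pi\cup\{y\})-F(\Pi)$. The martingale representation for Poisson functionals [17] gives
$$\operatorname{Var}F=n\int_0^1d\vartheta\int dy\;\mathbb E\big(\mathbb E[\mathcal D_yF\mid\Pi_\vartheta]^2\big).\tag{16}$$
Kunita's inequality [18] for the same martingale, followed by the inequalities of Minkowski and Jensen, gives for $q\ge2$
$$\|F-\mathbb EF\|_q\le C_q\Big\|\Big(\int|\mathcal D_yF|^2dy\Big)^{1/2}\Big\|_q+C_q\Big(\int\mathbb E|\mathcal D_yF|^qdy\Big)^{1/q}.\tag{17}$$

We measure the corrector by
$$H=\sup_{V\cap B_1}|\chi|,\qquad W=\|\nabla u\|_{L^2(V\cap B_1)}.$$
In $V$ the function $\chi^2$ is subharmonic, which controls $\chi$ on $\overline U$ by local averages over $G$. On an island $I$, the maximum principle bounds $|u-e\cdot x_I|$ by the larger of its boundary maximum and $\operatorname{diam}I$. Thus
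$$H\le C\rho(0)+C\|\chi\|_{L^2(G\cap B_{\rho(0)})}.\tag{18}$$
By Eq. (2), $H\prec R^C$. If $H\prec\Lambda$ with $\Lambda\ge1$, testing Eq. (3) with a cutoff multiple of $\chi$ gives $W\prec\Lambda$.

*Response to an insertion.* Assume $H\prec\Lambda$ and $W\prec\Lambda_1$, with $1\le\Lambda_1\le\Lambda$. We work on the good event and add an obstacle at $y\in B_{R^2}$. Primes refer to the new configuration.

The island containing $y$ has diameter at most $\ell$. Outside it, $V$, $V_\infty$ and $G$ are unchanged. Let $\zeta$ be a cutoff flattened for the new configuration, equal to one on $B_{2\ell}(y)$ and supported in $B_{5\ell}(y)$. Let $\|\cdot\|_y$ be the $L^2$ norm over the void part of $B_{C\ell}(y)$, and let bars denote means over $G'\cap B_{5\ell}(y)$.

The response $w=\chi'-\chi$ belongs to $H^1(V')$ and satisfies
$$\mathcal E'(w,k)=-\int_{V'}\big(\mu\chi\zeta k+\nabla u\cdot\nabla(\zeta k)\big).\tag{19}$$
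Take $k=w=(w-\bar w)+\bar w$. Using Eq. (10) and $\int\nabla u\cdot\nabla\zeta=-\mu\int_V\chi\zeta$, we find
$$\mathcal E'(w,w)^{1/2}\le C\ell^C\big(\|\nabla u\|_y+\|\chi\|_y/R\big).\tag{20}$$
This argument is local, so it holds in any configuration with $\rho(y)$ in place of $\ell$. Equations (11) and (18) now show that $\chi'\prec\Lambda$ near $y$.

Consider
$$F=L(\chi),\qquad L(k)=\int_Gfk+\int_{V_\infty}g\cdot\nabla k.$$
Here $f$ and $g$ are deterministic, $|f|\le Cr^{-d}1_{B_r}$ with $\ell\le r\le R$, and $g$ is supported in $B_R$. Let $v$ solve the dual problem $\mathcal E(v,k)=L(k)$. By Eq. (11),
$$\mathcal E(v,v)^{1/2}\prec r^{1-d/2}+\|g\|_2.$$

Test the equation for $v$ with $(1-\zeta)w$, and Eq. (19) with $(1-\zeta)v$. Subtraction gives
$$\mathcal D_yF=\int\nabla\zeta\cdot(v\nabla w-w\nabla v)+L'(\zeta\chi')-L(\zeta\chi).\tag{21}$$
Define
$$J(h,k)=\int\nabla\zeta\cdot\big[(h-\bar h)\nabla k-(k-\bar k)\nabla h\big].$$
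By Eq. (10), $J(h,k)\prec\|\nabla h\|_y\|\nabla k\|_y$, with the norms restricted to $V'_\infty$. The subtracted means are handled by the identities
$$\int\nabla\zeta\cdot\nabla w=\mu\int_V\zeta\chi-\mu\int_{V'}\zeta\chi',\qquad\int\nabla\zeta\cdot\nabla v=L(\zeta)-\mu\int_V\zeta v.$$
Consequently,
$$\mathcal D_yF=J(v,w)+O_\prec\big(\Lambda(\mu\|v\|_y+\|f\|_y+\|g\|_y)\big).\tag{22}$$

In an arbitrary configuration, Eq. (21) holds with a fixed smooth cutoff, up to a term that vanishes unless the new island meets the support of $f$ or $g$. For $\|g\|_2\le1$, Eq. (2) then gives $\|\mathcal D_yF\|_q\le C_qR^Ce^{-c_q|y|/R}$. The bad event and the region $|y|>R^2$ are therefore negligible.

We treat $f$ and $g$ separately and insert Eq. (22) in Eq. (17). The bound on $(\int|\mathcal D_yF|^2dy)^{1/2}$ also bounds $\sup_y|\mathcal D_yF|$, so both terms of Eq. (17) are controlled. The result is
$$F-\mathbb EF\prec r^{1-d/2}(\Lambda_1+\Lambda/r)+\Lambda\|g\|_2.\tag{23}$$
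For $g=0$, inversion symmetry gives $\mathbb EF=0$.

*Bound on the corrector.* Suppose that $H\prec\Lambda=R^a$ with $a>0$. We show that $a$ can be lowered. Write $I(s)=\int_{V\cap B_s}|\nabla u|^2$, and let $r<s\le R$ be distinct positive powers of $R$.

Test Eq. (3) with $\zeta^2\chi$, where $\zeta$ is now a flattened cutoff at scale $s$. This gives $I(s)\prec s^d+s^{-2}\int_{G\cap B_{2s}}\chi^2$. Cover $B_{2s}$ by balls of radius $r$, and use Eq. (10) and Eq. (23) with $\Lambda_1=\Lambda$:
$$I(s)\prec s^d+(r/s)^2I(Cs)+(s/r)^{d-2}\Lambda^2.$$
By stationarity $\|I(Cs)\|_q\le C\|I(s)\|_q$, so the middle term can be absorbed.

Next let $R^\epsilon\le s'\le s$. Test Eq. (3) with $\zeta^2(u-\bar u)$, using a flattened cutoff at scale $s'$ and the constant from Eq. (12). Since $u-\bar u\prec s'+\Lambda$,
$$I(s')\le C\,[I(6s')-I(s')]+O_\prec(\mu s'^{\,d+1}\Lambda^2).$$
The constant $C$ does not depend on $R$ or $\epsilon$. Add $CI(s')$ to both sides and iterate from $R^\epsilon$ to $s$. For a fixed $\alpha\in(0,1]$, this yields
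$$W^2\prec s^{-\alpha}I(s)+\mu s^{d+1}\Lambda^2\prec s^d+s^{-\alpha}(s/r)^{d-2}\Lambda^2+\mu s^{d+1}\Lambda^2.$$
Choosing $s^{d+1}=R^{\min(a,1)}$ and $s/r=s^{\alpha/(2d)}$ gives $W\prec\Lambda_1:=\Lambda s^{-\alpha/4}$.

Now apply Eqs. (10), (18) and (23) at a new scale $r_1$. They give $H\prec r_1^{1+d/2}\Lambda_1+\Lambda/r_1$. With $r_1^{2+d/2}=\Lambda/\Lambda_1$, the exponent $a$ has dropped by $c\min(a,1)$. Finitely many repetitions bring it below any positive number. Hence
$$H\prec1,\qquad W\prec1,\qquad F-\mathbb EF\prec r^{1-d/2}+\|g\|_2.\tag{24}$$
Equation (17) also shows directly that $\int g\,(1_G-p)$ and $\int g\,(1_{V_\infty}-\theta)$ are $O_\prec(\|g\|_2)$ for scalar $g$. These estimates are uniform for $0<n\le n_1<n_c$.

By Eq. (4), $\nu([\mu,2\mu])\le C\mu\langle\chi^2\rangle$. Summing dyadically gives
$$\nu((0,\mu])\prec\mu,\qquad\langle|\nabla u-\nabla u_0|^2\rangle\prec\mu,\tag{25}$$
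where $\nabla u_0$ is the limit of $\nabla u$ as $\mu\to0$. Interpolating dyadically between Eqs. (24) and (25) shows that the local energy of $u_0$ has all moments.

On a bounded void component, testing Eq. (3) with $u$ minus a constant gives $\int|\nabla u|^2\prec\mu$. Thus $\nabla u_0$ vanishes there, and isotropy yields
$$\mathbb E[1_{V_\infty}\nabla u]=\kappa e+O_\prec(1/R).$$

Moreover $\kappa>0$. Otherwise $\langle|\nabla u|^2\rangle\prec\mu$, and Eq. (10) with $s=R^{1/2}$ would give $\mathbb E\int_{G\cap B_s}|u-\bar u|^2\prec\mu s^{d+2}$. But $\chi\prec1$ makes the left side at least $s^{d+2}\ell^{-C}$.

*Polarizability.* Define the positive semidefinite matrix
$$M_\mu^{ij}(y)=\int_{V\setminus V'}\nabla u^i\cdot\nabla u^j+\mathcal E'(w^i,w^j).\tag{26}$$
Test Eq. (19) for $w^i$ with $w^j$, and test Eq. (3) for $u^j$ and $u'^j$ with $\zeta(u^i-\bar u^i)$. Up to $O_\prec(\mu)$, these give
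$$-\int(w^j-\bar w^j)\nabla\zeta\cdot\nabla u^i=\mathcal E'(w^i,w^j)+\int_{V'}\zeta\nabla u^i\cdot\nabla w^j,$$
$$\int(u^i-\bar u^i)\nabla\zeta\cdot\nabla w^j=\int_{V\setminus V'}\nabla u^i\cdot\nabla u^j-\int_{V'}\zeta\nabla u^i\cdot\nabla w^j.$$
Their sum is $J(u^i,w^j)=M_\mu^{ij}+O_\prec(\mu)$.

To compare $\mu$ with a value in $[\mu/2,\mu]$, use the same cutoff for both. The change of $J$ is controlled by the local changes of $\nabla u$ and $\nabla u'$. Equation (25) bounds the former. It also bounds the latter, by stationarity and the Mecke formula
$$n\,\mathbb E\int_{B_1}Y(\Pi\cup\{y\})\,dy=\mathbb E[\#(\Pi\cap B_1)\,Y(\Pi)].$$
Hence $M_\mu$ has a limit $M$, with
$$\|M_\mu-M\|_2\prec1/R.\tag{27}$$
Letting $\mu\to0$ in the local form of Eq. (20) shows that $M$ has all moments, uniformly for $n\le n_1$. In particular $Q<\infty$.

## 6. The effective medium

Let $d\le3$ and $r=R^{1-\gamma}$, with $\gamma>0$ small. Constants in exponents do not depend on $\gamma$. Take $g=0$, and let $f$ be a smooth radial probability density rescaled to $B_r$. We compare $v$ with the effective solution
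$$v_0=p\,(\theta\mu-\kappa\Delta)^{-1}f.$$
Young's inequality gives $\|\nabla^jv_0\|_q\le CR^{2-j-d+d/q+C\gamma}$ for $j\le3$, and $v_0$ decays exponentially on the scale $R$. The maximum principle gives $|v|\le CR^2r^{-d}$.

Put $k=1_{V_\infty}(v_0+\chi^i\partial_iv_0)-v$, summing over repeated indices. Testing Eq. (3) with $k\,\partial_iv_0$ yields
$$\mathcal E(k,k)=\int_{V_\infty}\chi^i\,\nabla\partial_iv_0\cdot\nabla k+\int kS,$$
where
$$S=(1_{V_\infty}-\theta)\mu v_0-(1_{V_\infty}\partial_ju^i-\kappa\delta_{ij})\,\partial_i\partial_jv_0-(1_G-p)f.$$
The equation for $v_0$ shows that $S$ vanishes outside $V_\infty$.

Write $Y=R^{1-d/2+C\gamma}$. By Eq. (24), $\|S\|_2\prec Y/R$, and the first integral is $O_\prec(YR^{-1}\mathcal E(k,k)^{1/2})$.

For the second integral, divide space into cubes $\Box$ of side $s=R^{1/2}$, and set $\eta=s^{-2b}$. Let $k_\Box$ be the mean of $k$ over the part of $G$ in the circumscribed ball. There are three contributions.

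1. Equation (24) and the estimates following it give $\int_\Box S\prec(1+s^{d/2}/R)\,T_\Box$, with deterministic $T_\Box$ satisfying $\sum T_\Box^2\le CY^2/R^2$. Since $\|k\|_2\le R\,\mathcal E(k,k)^{1/2}$, we get $\sum_\Box k_\Box\int_\Box S\prec YR^{-1/2}\mathcal E(k,k)^{1/2}$.

2. By Eq. (14), the integral of $(k-k_\Box)S$ outside $N_\eta$ obeys the same bound.

3. On $N_\eta$ we use $k\prec R^{2-d+C\gamma}$. The Cauchy–Schwarz inequality in the disorder gives $\mathbb E\int_{N_\eta}|S|\prec R^{C\gamma}\eta^{1/2}$, and $\eta^{1/2}\le R^{-1/3}$.

Together these show that
$$\mathbb E\,\mathcal E(k,k)\prec R^{2-d-1/3+C\gamma}.\tag{28}$$

Near $y$, the field $\nabla v$ equals $\partial_iv_0(y)\nabla u^i-\nabla k$, up to terms controlled by $\nabla^2v_0$. We insert this in Eq. (22), with $\Lambda=1$, and use Eqs. (27) and (28). For small $\gamma$,
$$\int\mathbb E\big|\mathcal D_yF-\nabla v_0(y)\cdot M(y)e\big|^2dy=o(R^{2-d}).\tag{29}$$

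Define the smoothed field
$$\psi_r(x)=p^{-1}\int_Gf(x'-x)\,\psi(x')\,dx'.$$
It has mean zero. Apply Eq. (29) at $\mu$ and at $\tau\mu$, and substitute the difference in Eq. (16). By isotropy, $\mathbb E(\mathbb E[M\mid\Pi_\vartheta]^2)$ is a multiple of the identity. Averaging over $e$ and using Plancherel's theorem gives
$$\mathbb E\psi_r^2=\frac{Q}{d\,\theta^2}\int\frac{d^dq}{(2\pi)^d}\frac{(\tau-1)^2\mu^2q^2}{(\mu+D_\infty q^2)^2(\tau\mu+D_\infty q^2)^2}+o(R^{2-d}).\tag{30}$$
The factor $|\hat f(q)|^2$ has been replaced by one, by dominated convergence on the scale $q\sim1/R$. The integral is a constant times $R^{2-d}$.

## 7. Velocity autocorrelation function

*Upper bounds.* Let $d\ge2$, $n<n_c$ and $r=R^{1-\gamma}$, and define $\psi_r$ as above. By Eq. (24), $\psi\prec1$ and $\psi_r\prec r^{1-d/2}$. By Eq. (3), $\psi$ has zero mean on every bounded void component.

Apply Eqs. (14) and (15) with $\eta=r^{-2b}$, and average over $B_r$. Since $p^{-1}\int_Gf-1\prec r^{-d/2}$, we obtain
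$$\langle|\psi-1_{V_\infty}\psi_r|^2\rangle\prec r^2\langle|\nabla\psi|^2\rangle+r^{-2b}+r^{-d}.\tag{31}$$

Put $\beta_*=\min(b,d/2-1)$. Suppose that $\nu((0,\mu])\prec\mu^{1+\beta}$ for some $0\le\beta\le\beta_*$. Equation (25) provides this for $\beta=0$. Since $\beta_*<1$, the spectral formula gives $\langle|\nabla\psi|^2\rangle\prec\mu^{1+\beta}$. Equations (4) and (31), with $\tau=2$, then give
$$\mu^{-1}\nu([\mu,2\mu])\le C\langle\psi^2\rangle\prec\mu^{\beta+\gamma}+\mu^{(1-\gamma)\beta_*}.$$
Iterating, and then letting $\gamma$ decrease, proves
$$\nu((0,\mu])\prec\mu^{1+\beta_*}.\tag{32}$$
For $d\ge4$ we have $\beta_*=b$, and Eq. (5) yields $|Z(t)|\le t^{-2-b+o(1)}$.

In the localized phase, let $h_t$ be the Neumann heat evolution of $e\cdot x$ minus its mean on each component. It is bounded by the diameter of the component. Put
$$m(t)=\langle h_t^2\rangle=\int e^{-2\lambda t}\lambda^{-1}d\nu.$$
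Then $\langle|\nabla h_t|^2\rangle\le m(t/2)/t$. Equation (15), with $R^2=t$ and $\eta=t^{-b(1-\gamma)}$, gives
$$m(t)\prec t^{-b(1-\gamma)}+t^{-\gamma}m(t/2).$$
Iteration yields $m(t)\le t^{-b+o(1)}$. Since $|Z(t)|\le Ct^{-2}m(t/4)$, the same upper bound on $|Z|$ follows.

*The hydrodynamic tail.* Let $d=2,3$. Equation (32) gives $\langle|\nabla\psi|^2\rangle\prec R^{-d}$. For small $\gamma$, the right side of Eq. (31) is therefore $o(R^{2-d})$. Here it is essential that $2b>d-2$.

Equation (24), applied to $\nabla f$, gives $\nabla\psi_r\prec r^{-d/2}$. Average $1_{V_\infty}\psi_r^2$ over a ball of radius $\sqrt r$. There $\psi_r$ is nearly constant, and the mean of $1_{V_\infty}$ is $\theta+O_\prec(r^{-d/4})$. Thus
$$\mathbb E[1_{V_\infty}\psi_r^2]=\theta\,\mathbb E\psi_r^2+O_\prec(r^{3/2-d}).$$
It follows that $\langle\psi^2\rangle=\theta\,\mathbb E\psi_r^2+o(R^{2-d})$.

Now compare Eqs. (4) and (30), and cancel $(\tau-1)^2\mu^2$. The inequality $1\le(\lambda+\tau\mu)/(\lambda+\mu)\le\tau$ allows us to let $\tau\downarrow1$ after $\mu\to0$. We find
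$$\frac\varphi6\int_0^\infty t^3e^{-\mu t}|Z(t)|\,dt=\int\frac{\lambda\,d\nu}{(\lambda+\mu)^4}\simeq\frac Q{d\,\theta}\int\frac{d^dq}{(2\pi)^d}\frac{q^2}{(\mu+D_\infty q^2)^4}.$$
The positivity of $Q$ is shown in Sec. 8.

The right side is the same transform of
$$\frac Q{d\,\varphi\theta}\int\frac{d^dq}{(2\pi)^d}\,q^2e^{-D_\infty q^2t}=At^{-(d+2)/2}.$$
Karamata's Tauberian theorem [19] gives $\int_0^Tt^3|Z|\,dt\simeq AT^{3-d/2}/(3-d/2)$. Since $|Z|$ is monotone, comparing this at $T$ and $(1\pm\epsilon)T$ proves Eq. (6).

*The tail due to necks.* Let $d\ge2$ and $n>0$ be arbitrary. Take $d$ centers forming a nearly regular simplex, such that the smallest sphere through them has radius in $(1,1+\eta)$. Use coordinates $(x_\perp,x_d)$ with origin at the center of this sphere and with the simplex in $x_d=0$.

Fix a small $a>0$. Place two further centers within $a/10$ of $(0,\pm(1+a))$, and no others within distance 3 of the origin. By the Mecke formula and the scaling used in Sec. 4, these arrangements have density at least $c\eta$.

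The origin lies well inside the simplex, so void points with $|x_\perp|\le a$ satisfy $c|x_\perp|\le\eta+x_d^2$. For small $\eta$, the side of the cylinder $\{|x_\perp|\le a,\ |x_d|\le2a\}$ is therefore covered by obstacles. Its ends are covered by the two extra balls. The void component $P$ of the origin lies in this cylinder and contains balls of fixed radius around $(0,\pm a/2)$.

Let $h=\max\{-1,\min(1,x_d/\sqrt\eta)\}$, and let $\xi$ be $x_d$ minus its mean on $P$. Since $h$ increases with $x_d$, we have $\int_P\xi h\ge c$. Also
$$\int_P|\nabla h|^2\le C\eta^{-1}\,\eta^{1/2}\,\eta^{d-1}=C\eta^{1/b}.$$
The spectral theorem gives $\|h-e^{t\Delta/2}h\|_2\le\sqrt t\,\|\nabla h\|_2$. For $\eta=c't^{-b}$ with $c'$ small, it follows that $\|e^{t\Delta/2}\xi\|_2\ge c$.

Different components contribute additively and positively to $\nu$. Summing over the coordinate directions and over these components gives
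$$\int_t^\infty(s-t)|Z(s)|\,ds=\frac1\varphi\int_{\lambda>0}\frac{e^{-\lambda t}}\lambda\,d\nu\ge c\,t^{-b}.\tag{33}$$
For $d\ge4$ we have $b<d/2-1$, so Eq. (33) excludes $Z=O(t^{-(d+2)/2})$ at every density.

Finally, suppose that $|Z(t)|\le t^{-2-b+o(1)}$. The range $s>t^{1+\epsilon}$ then contributes $o(t^{-b})$ to Eq. (33). Monotonicity gives $t^{2+2\epsilon}|Z(t)|\ge ct^{-b}$ for every $\epsilon>0$. This completes the proofs of (B) and (C).

## 8. Amplitude and discussion

The mean polarizability can be read off from the conductivity. Set
$$\kappa_\mu=\langle\mu\chi^2+|\nabla u|^2\rangle=\int\frac{\mu\,d\nu}{\mu+\lambda},$$
which tends to $\kappa$ as $\mu\to0$. At fixed $\mu$, Eq. (2) shows that the energy in a unit cell is bounded and depends exponentially weakly on distant centers. Finite-volume approximation then gives $\partial_n\mathbb EF=\int\mathbb E\,\mathcal D_yF\,dy$ for this energy.

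By Eq. (3), an insertion changes the total energy by $-e\cdot M_\mu e-\mu\int_{V\setminus V'}\chi^2$. By stationarity, the mean of this change is $\partial_n\kappa_\mu$. The convergence in Eq. (27) is locally uniform in $n\in(0,n_c)$, so
$$-\kappa'(n)=\mathbb E[e\cdot Me]\ge|B_1|\,\kappa>0.\tag{34}$$
The inequality comes from the first term in Eq. (26).

Jensen's inequality in Eq. (7) gives $Q\ge n\kappa'(n)^2$. Equality would force $M$ to be deterministic. But $M=0$ with positive probability, namely when the added ball is already covered. Hence
$$A>\frac{2\pi n\,\kappa'(n)^2}{\varphi\,\theta\,(4\pi D_\infty)^{(d+2)/2}}.\tag{35}$$
Replacing $M$ by its mean amounts to keeping only density fluctuations, in the spirit of Ref. [4]. This replacement strictly underestimates the tail.

It remains to take the dilute limit. At fixed $\mu$, Eq. (2) gives $\langle|\nabla\chi|^2\rangle\to0$ as $n\to0$. Since Eq. (25) is uniform in $n$, we get $\nabla u_0\to e$ and $\kappa,\theta,\varphi\to1$.

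Suppose that no obstacle lies within distance $L$ of $y$. By its variational characterization, $\mathcal E'(w,w)$ lies between the energies of the same problem on the shell $1<|x-y|<L$ with Dirichlet and with Neumann outer conditions. Let $\mu\to0$, then $n\to0$, then $L\to\infty$. Both energies tend to $|B_1|/(d-1)$, the energy of the dipole $e\cdot x/((d-1)|x|^d)$ outside the unit ball.

The first term in Eq. (26) tends to $|B_1|\delta_{ij}$. For both $d=2$ and $d=3$ it follows that $M^{ij}\to2\pi\delta_{ij}$ in probability. The uniform moment bounds give convergence in $L^2$. Thus $Q/n\to4\pi^2$, and Eq. (6) reduces to Eq. (1). This completes the proof of (A) and shows that the limits of low density and long time commute for $d=2,3$.

In the plane, integrating Eq. (6) twice gives
$$\delta r^2(t)=4Dt+4A\ln t+o(\ln t)$$
throughout the diffusive phase. On the localized side, (C) gives $Z(t)=-t^{-4+o(1)}$ instead of the $t^{-3}$ law proposed in Ref. [6]. The reason is that a planar gap of width $\eta$ has diffusive conductance of order $\sqrt\eta$, while ballistic escape is proportional to $\eta$. The simulations of Ref. [6] use short ballistic flights, which might restore the ballistic exponent for the narrowest gaps. We have not tested this explanation.

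## 9. Conclusion and Outlook

Two mechanisms compete in the Brownian Lorentz model. Large-scale fluctuations of the conductivity give the exponent $(d+2)/2$, and narrow necks give $2+2/(2d-3)$. The first prevails in the plane and, for nonpercolating obstacles, in three dimensions. The second prevails in higher dimensions and in the localized phase. For the planar model of Ref. [3], the decay exponent is thereby determined at every density except the critical one.

Several questions remain open. For $d\ge3$, our upper bounds do not cover the densities at which both the obstacles and the void percolate. For the tail due to necks we have obtained the exponent but not the amplitude. Its lower bound uses closed pockets, so it concerns the average over all starting points. The behavior of $Q$ near the percolation threshold is also unknown.
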